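# The isomorphism problem for virtually special groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the isomorphism problem for groups in which some subgroup of finite index is the fundamental group of a compact special cube complex. The groups may have torsion and need not act cocompactly on a cube complex. We also solve the Whitehead problem and the simultaneous conjugacy problem in this class, and the conjugacy problem for finite groups of outer automorphisms of a centreless special group. The method is to show that two such groups which are isomorphic in a nonstandard model of set theory are in fact isomorphic.

## 1. Introduction

Dehn's isomorphism problem asks for an algorithm that decides whether two finite presentations define the same group. Adian and Rabin showed that none exists, so one restricts to a class of groups. In this paper an algorithm receives only presentations, with the promise that the groups lie in the class.

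The main geometric solutions rest on negative curvature. Sela [Se] treated rigid torsion-free hyperbolic groups, and Dahmani and Groves [DGr] treated all toral relatively hyperbolic groups. Dahmani and Guirardel [DGu] overcame the difficulty of torsion for hyperbolic groups, and Dahmani and Touikan [DT] allowed nilpotent parabolic subgroups. In these classes, direct products are confined to subgroups that are isolated from one another. For groups with overlapping products, there are solutions for families with preferred presentations, such as graph products [EH] and Coxeter groups [F3].

We call a group *special* if it is the fundamental group of a compact special cube complex, with two-sided hyperplanes [HW]. It is *virtually special* if it has a special subgroup of finite index.

**Theorem A.** *The isomorphism problem is solvable for virtually special groups.*

This class contains right-angled Artin and Coxeter groups, graph braid groups and crystallographic groups. It contains all cubulated hyperbolic groups [Ag], as well as limit groups and the fundamental groups of finite volume hyperbolic 3-manifolds [Wi]. It is closed under commensurability and under free and direct products.

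Compactness cannot be dropped: Bridson [Br] proved that the isomorphism problem is unsolvable among the finitely presented subgroups of a certain right-angled Artin group.

Theorem A is the case $r=0$ of the following result. For right-angled Artin groups, orbit problems of this kind were solved by Day [Da].

**Theorem B.** *There is an algorithm which, given virtually special groups $G,H$ and finite tuples $S_1,\dots,S_r$ in $G$ and $S'_1,\dots,S'_r$ in $H$, decides whether some isomorphism $G\to H$ takes each $S_k$ to a conjugate of $S'_k$.*

Finite extensions are a serious matter here. They need not preserve any cubulation, and in general even solvability of the conjugacy problem does not pass to them. Conjugacy in special groups is treated in [CGW]. We extend its solvability to the whole class.

**Theorem C.** *The simultaneous conjugacy problem is uniformly solvable in virtually special groups.*

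**Corollary D.** *There is an algorithm which, given a special group $G_0$ with trivial centre and two finite subgroups of $\mathrm{Out}(G_0)$, decides whether they are conjugate.*

**Corollary E.** *The homeomorphism problem is solvable for closed non-positively curved manifolds of dimension at least $5$ with virtually special fundamental group.*

The closest earlier work is Fioravanti's theorem that $\mathrm{Out}(G)$ is finitely generated when $G$ is special [F2]. Its proof is not effective, and we do not use the theorem. We do borrow the idea of treating, one at a time, the subgroups that are parabolic for every embedding in a right-angled Artin group.

Our algorithms come with no bound on their running time. They do not cover all hyperbolic groups or all cubulated groups.

## 2. Strategy

Isomorphisms can be enumerated, so the task is to certify that two groups are not isomorphic. Our certificate is a formal proof. By Gödel's completeness theorem such a proof exists unless the groups are isomorphic in some model of set theory. That isomorphism may send generators to words of infinite length, and we must replace it by a real one. The use of nonstandard models to extract bounds has a long history; see for instance [DS].

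Write $\mathbf H$ for the model's version of $H$. There are finitely many conjugacy classes of canonical subgroups, which we call *firm*. Adjoining their nonstandard elements one class at a time gives a chain
$$H=\Gamma_0\le \Gamma_1\le\dots\le\Gamma_m=\mathbf H .$$
Each step resembles an extension of centralizers. The coset space $\Gamma_{j}/\Gamma_{j-1}$ is a graph much like a right-angled building (Section 4). Its definition is algebraic, so finite extensions act on it even when they do not act on the cube complex.

We then descend the chain. An isomorphism that matches the $j$-th terms for $G$ and $H$ is corrected so that it matches the preceding terms (Section 6). The correction is assembled from a local one, on a single firm subgroup. For an abelian subgroup the local problem is solved by the algorithm of Grunewald and Segal.

For a non-abelian subgroup the local problem is Proposition 5.1. It concerns one acylindrical action on a hyperbolic space, and it is the only place where $\mathbb R$-trees appear. We defer its proof to Section 8.

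## 3. Special groups

### 3.1. Right-angled Artin groups

Let $\mathbb A$ be a right-angled Artin group on $n$ generators. A *parabolic* subgroup is a conjugate $P=x\mathbb A_\Delta x^{-1}$ of the subgroup generated by a set $\Delta$ of generators. We put $P^\perp=x\mathbb A_{\Delta^\perp}x^{-1}$, where $\Delta^\perp$ consists of the generators outside $\Delta$ that commute with $\Delta$. A non-trivial parabolic subgroup is *irreducible* if it is not a direct product of two smaller ones. We write $\mathrm{Pc}(S)$ for the smallest parabolic subgroup containing $S$.

A subgroup is *convex-cocompact* if it acts cocompactly on a convex subgraph $Y$ of the Cayley graph. Special groups are exactly the groups with a convex-cocompact embedding in some $\mathbb A$ [HW]. We use the following standard facts; see [Ser], [MO], [F1, §3] and [F2, §2].

**(S1)** Parabolic subgroups are closed under intersection, and a chain of non-trivial ones has at most $n$ terms. The normalizer of $P$ is $P\times P^\perp$. If $\mathrm{Pc}(h)$ has irreducible factors $P_1,\dots,P_k$, then $h$ and its non-trivial powers all have centralizer $C_1\times\dots\times C_k\times \mathrm{Pc}(h)^\perp$, with $C_i\le P_i$ cyclic. If $\mathrm{Pc}(L)$ is irreducible, then the subgroup $L$ contains an $h$ with $\mathrm{Pc}(h)=\mathrm{Pc}(L)$.

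**(S2)** Centralizers, parabolic subgroups and intersections of convex-cocompact subgroups are convex-cocompact. Let $L$ be convex-cocompact, and let $P_i$ be the irreducible factors of $\mathrm{Pc}(L)$. The *factors* $L\cap P_i$ of $L$ have parabolic closure $P_i$, and their product has finite index in $L$. Each is cyclic or non-abelian. The projection of $L$ to $P_i$ is convex-cocompact.

**(S3)** Let $H_0$ be convex-cocompact. We call $H_0\cap P$ the *trace* of $P$, and we call traces the *parabolic subgroups of $H_0$*. Each has the form $H_0\cap y\mathbb A_\Delta y^{-1}$ with $y\in Y$, so there are finitely many conjugacy classes. Their centralizers and normalizers in $H_0$ are again parabolic.

By (S1), a non-abelian subgroup $L$ with irreducible parabolic closure has centralizer $\mathrm{Pc}(L)^\perp$, and so does $[L,L]$. For any subgroup $L$, the projections of $[L,L]$ to the irreducible factors of $\mathrm{Pc}([L,L])$ are non-abelian. Hence the centralizer of a commutator subgroup is always parabolic.

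The walls (hyperplanes) labelled by a generator $v$ are the edges of a tree $T_v$. For the wall $w$ dual to an edge $(y,yv)$ put $t_w=yvy^{-1}$. The stabilizer of $w$ is $\langle t_w\rangle^\perp$, and crossing walls have commuting $t_w$. The set
$$\mathcal W(P)=\{w: t_w\in P\}$$
consists of the walls crossing $x\mathbb A_\Delta$, when $P=x\mathbb A_\Delta x^{-1}$. Note that $\mathcal W(P)\cap\mathcal W(P')=\mathcal W(P\cap P')$.

Let $\mathcal W(y,y')$ be the set of walls separating two vertices. The corresponding $t_w$ generate a parabolic subgroup $P(y,y')=y\mathbb A_\Delta y^{-1}$, where $\Delta$ is the set of their labels. Geodesics from $y$ to $y'$ correspond to linear orders on $\mathcal W(y,y')$ that refine the nesting order. Each $\mathcal W(P)$ meets $\mathcal W(y,y')$ in a subset that is convex for the nesting order.

**(S4)** *If $h$ is hyperbolic on $T_v$, then $\mathcal W(P)$ either contains the axis of $h$ or meets it in a segment of fewer than $n+2$ periods.*

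To see this, suppose that $\mathcal W(P)$ contains $n+1$ consecutive periods. Let $P_i$ be the parabolic closure of the $t_w$ in the first $i$ of them. Then $P_i=P_{i+1}$ for some $i$. So $h$ normalizes $P_i$, and $\mathcal W(P_i)$ contains the axis.

### 3.2. Algorithmic tools

Fix a finite fragment $\mathsf T$ of ZFC that proves the finitely many general statements which we shall apply inside its models. By the reflection theorem $\mathsf T$ has a transitive model, so the arithmetical statements it proves are true.

From now on $\mathcal M$ is an arbitrary model of $\mathsf T$. After passing to an ultrapower, we may assume that every real number is infinitely close to a rational of $\mathcal M$.

Objects of $\mathcal M$ are *internal*, and the copies in $\mathcal M$ of finite combinatorial objects are *standard*. The word *finite* always has its real meaning. For a finitely presented group $G$, the bold letter $\mathbf G$ denotes the group that $\mathcal M$ builds from the presentation. For a finitely generated subgroup $L$, we write $\mathbf L$ for the internal subgroup with the same generators, and we call it standard too. We also consider subgroups of $\mathbf G$ that are not internal, and apply ordinary mathematics to them.

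We use two principles.

* **Overspill.** An internal set of finite natural numbers is bounded. An internal set containing every infinite natural number contains a finite one.
* **Absoluteness.** A question about standard data that is answered by a provably correct algorithm has the same answer in $\mathcal M$.

Normal forms and fibre products of cube complexes give such algorithms in special groups. They solve the word problem, membership in convex-cocompact subgroups and conjugacy of parabolic subgroups. They also compute the intersections, parabolic closures, factors, centralizers and normalizers above. Subgroups of a given finite index are computable as well. All these constructions therefore commute with passage to $\mathcal M$. In particular, a virtually special group $G$ embeds in $\mathbf G$.

### 3.3. Firm subgroups

A *pair* $(H,H_0)$ consists of a group $H$ and a special normal subgroup $H_0$ of finite index. It comes with an internal set of convex-cocompact embeddings of $\mathbf H_0$ that is invariant under conjugation by $\mathbf H$ and contains a standard embedding. Unless we say otherwise, this is the set of all such embeddings. Geometry always refers to the standard embedding and its convex subgraph $Y$.

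An internal subgroup of $\mathbf H_0$ is *firm* if it is parabolic for every embedding in the set. By §3.1, firm subgroups are closed under intersections, centralizers and normalizers in $\mathbf H_0$. Centralizers of non-abelian factors of firm subgroups are firm. There are finitely many conjugacy classes of firm subgroups, each with a standard representative.

We call the pair *irreducible* if $H_0$ is non-abelian and has a single factor. A *virtual product* is a group with a subgroup of finite index that is a direct product of two infinite groups.

**Lemma 3.1.**

1. *The smallest firm subgroup containing a standard parabolic subgroup is standard.*
2. *In an irreducible pair, every internal virtual product in $\mathbf H_0$ lies in a proper firm subgroup.*

*Proof.* (1) Let $Z$ be the smallest firm subgroup containing $\mathbf L$. Conjugate $Z$ to a standard subgroup $Z'$. Then conjugate the image of $\mathbf L$, inside $Z'$, to a standard subgroup $\mathbf L'$. By absoluteness a standard element conjugates $\mathbf L'$ to $\mathbf L$, and it conjugates $Z'$ to $Z$.

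(2) No element of a virtual product has cyclic centralizer in it. So in any embedding its parabolic closure is reducible, by (S1), and the trace of that closure is a virtual product, by (S2). Hence maximal virtual products exist and are firm. They are proper, since some element of $\mathbf H_0$ has cyclic centralizer. ∎

### 3.4. Tame elements

An *ideal* is a non-empty family $\mathcal D$ of firm subgroups that is closed under conjugation by $\mathbf H$ and under passing to firm subgroups. Put
$$\Gamma_{\mathcal D}=\Gamma_{\mathcal D}(H)=\big\langle H,\ \mathbf Z : \mathbf Z\in\mathcal D \text{ standard}\big\rangle\le\mathbf H,$$
where only finite products are allowed. The trivial ideal gives $H$, and the ideal of all firm subgroups gives $\mathbf H$.

The *relative metric* on $\mathbf H$ is the internal word metric given by a finite generating set of $H$ and finitely many standard subgroups representing $\mathcal D$. Thus $\Gamma_{\mathcal D}$ is the set of elements of finite relative length.

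Call a parabolic subgroup $P$ of $\mathbb A$ *low* if its trace lies in a member of $\mathcal D$. The *size* of a set of walls is the least number of sets needed to cover it, each being a single wall or $\mathcal W(P)$ with $P$ low. Let $\hat d$ be the metric on $Y$ obtained by adding an edge from $y$ to $y'$ whenever $P(y,y')$ is low.

**Lemma 3.2.** *With finite constants, $(Y,\hat d)$ is $\mathbf H_0$-equivariantly quasi-isometric to $\mathbf H$ with its relative metric. If $\mathcal W(y,y')$ has size $k$, then $k\le\hat d(y,y')\le 4^k$. In particular, for $y$ standard, an element $h\in\mathbf H_0$ lies in $\Gamma_{\mathcal D}$ if and only if $\mathcal W(y,hy)$ has finite size.*

*Proof.* Each member of $\mathcal D$ has an orbit of diameter at most one.

Conversely, consider an added edge starting at one of finitely many standard orbit representatives $y$. It ends in $Y\cap y\mathbb A_\Delta$, with $y\mathbb A_\Delta y^{-1}$ low. The trace of this parabolic subgroup acts cocompactly on that set, and lies in a standard member of $\mathcal D$ by Lemma 3.1. This gives the quasi-isometry.

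Clearly $k\le \hat d$. Each of the $k$ covering sets is convex in $\mathcal W(y,y')$, so it is a difference of two initial segments. Group the walls according to which of these $2k$ initial segments contain them. Some geodesic crosses the groups one after another, and each group lies in one covering set. ∎

### 3.5. Irreducible pairs

For an irreducible pair, we call $\Gamma_{\mathcal D}$ the *tame subgroup* when $\mathcal D$ consists of all proper firm subgroups. The next lemma is modelled on [KK] and [BHS]. We prove it because we need the constants to be finite.

**Lemma 3.3.** *For an irreducible pair and this ideal, the relative metric is hyperbolic and the action of $\mathbf H$ is acylindrical, with finite constants. A non-trivial $h\in\mathbf H_0$ either lies in a proper firm subgroup or is loxodromic. In the second case its centralizer in $\mathbf H_0$ is cyclic, and its stable translation length is at least a fixed positive real number.*

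*Proof.* We work in $(Y,\hat d)$. By Lemma 3.1(2), if $P'\le P^\perp$ and $P'$ has non-trivial trace, then $P$ is low.

Let $p$ lie in the interval $I(y,y')$ of $Y$, and let $z$ be any vertex. Let $p_1$ and $p_2$ be the medians of $(p,y,z)$ and $(p,y',z)$. Every wall of $\mathcal W(p,p_1)$ crosses every wall of $\mathcal W(p,p_2)$. So one of the $P(p,p_i)$ is low, and $p$ is within distance one of $I(y,z)\cup I(z,y')$. Also $I(y,y')$ has diameter at most one when $\hat d(y,y')\le 1$. These two properties imply hyperbolicity, with an explicit constant [Bo, Proposition 3.1].

Suppose that $h\neq 1$ lies in no proper firm subgroup. Its centralizer is not a virtual product. So it is cyclic, and $\mathrm{Pc}(h)$ is irreducible. Take an axis of $h$ in some $T_v$. The parabolic closure of the $t_w$ on it is normalized by $h$, so it equals $\mathrm{Pc}(h)$, which is not low. By (S4), $\hat d(y,h^ky)\ge |k|/(n+2)$.

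For acylindricity, let $R$ be finite and $\hat d(y,y')$ infinite. By overspill it suffices to bound, in terms of $R$, the set $S$ of elements of $\mathbf H_0$ that move both points by at most $R$.

For some $v$, the $v$-walls in $\mathcal W(y,y')$ form a segment $\sigma\subset T_v$ of infinite size. A non-trivial $g\in\mathbf H_0$ cannot fix a segment of infinite size: the parabolic closure $P$ of its $t_w$ would have $g\in P^\perp$, and so would be low.

For $g\in S$, the part of $\sigma$ outside the axis or fixed set of $g$ lies in $\mathcal W(y,gy)\cup\mathcal W(y',gy')$. Hence each non-trivial $g\in S$ is hyperbolic on $T_v$. Its period has size at most $R$, and its axis contains all of $\sigma$ except a set of size at most $2R$.

It follows that the commutator of two elements of $S$ fixes a segment of infinite size, and is trivial. So $S$ generates an abelian group acting faithfully by translations on one axis. This group is cyclic, and (S4) gives $|S|\le 2(n+2)R+1$. ∎

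## 4. Adjoining one class of firm subgroups

Let $\mathcal D$ be an ideal, and let $\mathbf E$ be a standard firm subgroup that is minimal outside $\mathcal D$. Adding its conjugates gives an ideal $\mathcal D^+$. Write $\Gamma\le\Gamma^+$ for the two corresponding subgroups.

A factor of $\mathbf E$ is *new* if it lies in no member of $\mathcal D$. If no factor is new then $\Gamma^+=\Gamma$, by (S2) and Lemma 3.1. So assume that $C$ is a new factor. Then $\mathbf E$ is the smallest firm subgroup containing $C$, and
$$C\text{ and }\mathbf E\text{ have the same centralizer in }\mathbf H_0. \tag{4.1}$$
Indeed, if $E$ is abelian, an element centralizing $C$ normalizes $\mathbf E$, and so centralizes it. If $E$ is non-abelian, its cyclic factors lie in its centre, which belongs to $\mathcal D$. So $C$ is non-abelian, and its double centralizer is firm and contains $\mathbf E$. In this case $C$ is the only non-abelian factor.

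### 4.1. The graph $\mathcal Q$

A *domain* is a $\Gamma^+$-conjugate $V$ of $\mathbf E$. Its *carrier* is the set of cosets $\gamma\Gamma$ with $\gamma\mathbf E\gamma^{-1}=V$.

The graph $\mathcal Q$ has vertex set $\Gamma^+/\Gamma$. For $x$ in the carrier of $V$ and $z\in V$ with $zx\ne x$, it has an edge from $x$ to $zx$ *labelled* $V$. This graph is connected, and $\Gamma^+$ acts on it.

There are two moves on paths. A *swap* exchanges two consecutive edges with distinct commuting labels, replacing $x,zx,z'zx$ by $x,z'x,z'zx$. A *merge* replaces two consecutive edges with the same label by at most one edge.

**Lemma 4.1.** *There is a $\Gamma^+$-equivariant family of surjections $\pi_V$ from the vertices of $\mathcal Q$ to sets $\Omega_V$, with the following properties.*

1. *The value of $\pi_V$ changes along an edge if and only if the edge is labelled $V$.*
2. *If $V\ne V'$ do not commute, then $\pi_V$ has a constant value $\rho_V(V')$ on the carrier of $V'$.*
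3. *Swaps and merges turn any path into one with distinct labels.*
4. *If $V\neq V'$ do not commute, then every vertex $x$ has $\pi_V(x)=\rho_V(V')$ or $\pi_{V'}(x)=\rho_{V'}(V)$.*

Property (4) is an exact form of Behrstock's inequality.

*Proof.* Fix a standard $y\in Y$. Every vertex has the form $h\Gamma$ with $h\in\mathbf H_0$. Declare that $\pi_V(h\Gamma)=\pi_V(h'\Gamma)$ when $\mathcal W(hy,h'y)\cap\mathcal W(\mathrm{Pc}\,V)$ has finite size with respect to $\mathcal D$. This is well defined by Lemma 3.2.

A vertex in the carrier of $V'$ can be written $h\Gamma$ with $h^{-1}V'h$ standard. So along an edge labelled $V'$, all but finitely many of the walls crossed lie in $\mathcal W(\mathrm{Pc}\,V')$. If $V\ne V'$ then $V\cap V'\in\mathcal D$, so $\pi_V$ does not change. If $V=V'$ it changes, by Lemma 3.2. This proves (1).

Likewise, between two vertices of the carrier of $V'$, all but finitely many walls lie in $\mathcal W(P\times P^\perp)$, where $P=\mathrm{Pc}\,V'$. So $\pi_V$ is constant on this carrier unless the firm subgroup $V\cap N(V')$ equals $V$. In that case a new factor of $V$ lies in $P$ or in $P^\perp$. It does not lie in $V\cap V'$, so it commutes with $V'$, and so does $V$ by (4.1). This proves (2).

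For (3), take a closest pair of edges with the same label $V$. Each label $V'$ between them occurs there exactly once, so $\pi_{V'}$ takes two values on the carrier of $V$. By (2), $V'$ commutes with $V$. So we can bring the two edges together and merge them.

By (1) and (3), $\pi_V(x)=\pi_V(x')$ if and only if some path from $x$ to $x'$ avoids the label $V$. This gives equivariance under all of $\Gamma^+$.

For (4), take a shortest path from $x$ to the carrier of $V'$. It avoids the label $V'$. If $\pi_V(x)\ne\rho_V(V')$ it meets the carrier of $V$, and then $\pi_{V'}(x)=\rho_{V'}(V)$. ∎

We say that $V$ *separates* a set of vertices if $\pi_V$ is not constant on it. The distance between two vertices is the number of domains separating them.

By (1) and (3), $V$ acts transitively on $\Omega_V$. For $x$ in its carrier, $x$ and $\pi_V(x)$ have the same stabilizer in $V$. In particular $\Omega_{\mathbf E}=\mathbf E/(\mathbf E\cap\Gamma)$.

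### 4.2. The local models

Let $N$ be the normalizer of $E$ in $H$.

**Abelian case.** The group $N$ acts on $E$ through a finite group $\Phi$. Let $E^-$ be the subgroup of elements with a non-trivial power in the product of the factors that are not new. Equivalently, this is the closure under roots of the subgroup generated by the proper firm subgroups. Put $B=E/E^-$.

By (S4) and Lemma 3.2, $\mathbf E\cap\Gamma=E+\mathbf E^-$. So $\Omega_{\mathbf E}$ is an affine space over $\mathbf B/B$, which is a $\mathbb Q$-vector space. The normalizer of $\mathbf E$ in $\Gamma^+$ acts on it affinely, with linear part in $\Phi$.

**Non-abelian case.** Let $A$ be the centre of $E$, let $K$ be its centralizer in $H_0$, and put $F=N/K$.

Projection to the closures of the cyclic factors gives a homomorphism $E\to A\otimes\mathbb Q$. It is the identity on $A$ and is invariant under $N\cap H_0$. Average it over $N/(N\cap H_0)$, and let $D$ be the kernel of the result. Then $D$ is normal in $N$, and it maps isomorphically onto a subgroup $F_0$ of finite index in $F$.

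Give $F_0$ the embeddings obtained from those of $\mathbf H_0$ by projecting to the closure of the non-abelian factor of $\mathbf E$. Then $(F,F_0)$ is an irreducible pair. Its firm subgroups are the images of the groups $\mathbf D\cap Z$, where $Z$ is firm and $\mathbf A\le Z\le\mathbf E$. So the two notions of "low" agree inside $\mathrm{Pc}(C)$.

Let $T\le\mathbf F$ be the tame subgroup. Elements of $\mathbf K$ lie in $\mathrm{Pc}(C)^\perp$, so they act trivially on $\Omega_{\mathbf E}$. Lemma 3.2 now shows that the normalizer of $\mathbf E$ in $\Gamma^+$ acts on $\Omega_{\mathbf E}$ through $\mathbf F$, and that
$$\Omega_{\mathbf E}=\mathbf F/T .$$
The normalizer of $\mathbf E$ in $\Gamma$ maps onto $T$.

**Lemma 4.2.** *For any ideal $\mathcal D$, every finite subgroup of $\Gamma_{\mathcal D}$ is conjugate in $\Gamma_{\mathcal D}$ into $H$.*

*Proof.* By induction on the ideal, it suffices to show that a finite subgroup of $\Gamma^+$ fixes a vertex of $\mathcal Q$.

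A *prism* is a set $V_1\cdots V_kx$, where the $V_i$ are distinct commuting domains whose carriers contain $x$. As in Davis's realization of a right-angled building, the prisms ordered by inclusion are the vertices of a cube complex. It is simply connected by Lemma 4.1(3). Its links are flag, because commutation is a condition on pairs. Its dimension is at most $n$. So it is CAT(0), and our finite group preserves a prism.

That prism is identified with $\prod\Omega_{V_i}$. It therefore suffices to show that a finite group normalizing $V$ fixes a point of $\Omega_V$. In the abelian case, take a barycentre. In the non-abelian case, the group has an orbit of finite diameter in $\mathbf F$, by hyperbolicity, and so it fixes a coset of $T$. ∎

## 5. Conjugacy

The following proposition is proved in Section 8, using only Sections 3 and 4.

**Proposition 5.1.** *Let $(F,F_0)$ be an irreducible pair with tame subgroup $T$.*

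1. *If $S\subset T$ is internal, $g\in\mathbf F$ and $g^{-1}Sg\subset T$, then $g=zt$, where $t\in T$ and $z\in\mathbf F_0$ centralizes $S$.*
2. *Let $(F',F'_0)$ be a second irreducible pair, with tame subgroup $T'$. Suppose that an internal isomorphism identifies $\mathbf F$ with $\mathbf F'$, matching $\mathbf F_0$ with $\mathbf F_0'$ and matching the firm subgroups. Let $S_1,\dots,S_r$ be internal sets with $S_i\subset T\cap g_iT'g_i^{-1}$. Then there are an internal automorphism $\beta$ of $\mathbf F$, trivial modulo $\mathbf F_0$, and elements $n_i\in\mathbf F_0$ such that*
$$\beta(T)=T',\qquad n_ig_i\in T',\qquad \beta(s)=n_isn_i^{-1}\ \text{ for } s\in S_i .$$

In the situation of (2), take for $S_1$ a finite generating set of $F$, with $g_1=1$. This shows that
$$T\le T'\quad\Longrightarrow\quad T=T'. \tag{5.1}$$

**Proposition 5.2.** *Let $(H,H_0)$ be a pair, $\mathcal D$ an ideal and $S\subset\Gamma_{\mathcal D}$ a finite set. If $g\in\mathbf H$ and $g^{-1}Sg\subset\Gamma_{\mathcal D}$, then $g=z\gamma$, where $z$ centralizes $S$ and $\gamma\in\Gamma_{\mathcal D}$.*

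*Proof.* By downward induction on $\mathcal D$ we may assume that $g\in\Gamma^+$. Then $S$ fixes the vertices $x=\Gamma$ and $x'=g\Gamma$ of $\mathcal Q$. If they differ, we find an element that centralizes $S$ and moves $x$ closer to $x'$.

Consider the domains that separate $x$ from $x'$ and whose carriers contain $x$. There is at least one. They commute, by Lemma 4.1(4), and $\langle S\rangle$ permutes them. Let $V$ be one of them. Its stabilizer $\Lambda$ in $\langle S\rangle$ is finitely generated, and fixes $p=\pi_V(x)$ and $p'=\pi_V(x')$.

Some $z\in V$ centralizes $\Lambda$ and takes $p$ to $p'$. In the abelian case, divide the invariant vector $p'-p$ by the order of the image of $\Lambda$ in $\Phi$, lift it to $V$, and sum over that image. In the non-abelian case, apply Proposition 5.1(1) and lift the resulting element to $\mathbf D$. Its commutators with $\Lambda$ lie in $\mathbf D\cap\mathbf K=1$.

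The product of the conjugates of $z$, taken over $\langle S\rangle/\Lambda$, is the required element. ∎

**Corollary 5.3.** *Suppose that a finite set $S\subset\Gamma_{\mathcal D}$ lies in a conjugate of a standard $\mathbf Z\in\mathcal D$. Then $S$ lies in a $\Gamma_{\mathcal D}$-conjugate of $\mathbf Z$. In particular, the internal subgroup generated by $S$ lies in $\Gamma_{\mathcal D}$.* ∎

## 6. Descent

Let $(G,G_0)$ and $(H,H_0)$ be pairs, and let $\varphi:\mathbf G\to\mathbf H$ be an internal isomorphism with $\varphi(\mathbf G_0)=\mathbf H_0$. It matches the firm subgroups. We say that an automorphism is *inner on* a set if it agrees there with a conjugation.

**Theorem 6.1.** *Let $\mathcal D$ be an ideal for $G$. Let $S_1,\dots,S_r$ be finite subsets of $\Gamma_{\mathcal D}(G)$ whose images are conjugate into $\Gamma_{\varphi\mathcal D}(H)$. Then there is an internal automorphism $\alpha$ of $\mathbf G$, preserving $\mathbf G_0$ and inner on each $S_k$, such that*
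$$\varphi\alpha\big(\Gamma_{\mathcal D}(G)\big)=\Gamma_{\varphi\mathcal D}(H).$$

We argue by downward induction on $\mathcal D$. There is nothing to prove when $\mathcal D$ contains $\mathbf G_0$. Otherwise, choose $\mathbf E$ and $\mathcal D^+$ as in Section 4. We write $\Gamma_G\le\Gamma^+_G$ and $\Gamma_H\le\Gamma_H^+$ for the groups on the two sides, and $\mathcal Q_G,\mathcal Q_H$ for the graphs.

### 6.1. A minimal configuration

Enlarge the list $S_k$ to include generating sets of standard representatives $\mathbf L$ of $\mathcal D$. Call $\psi=\varphi\alpha$ *admissible* if $\alpha$ preserves $\mathbf G_0$ and the conjugacy class of $\mathbf E$, the map $\alpha$ is inner on each $S_k$, and $\psi(G)\subset\Gamma_H^+$.

By induction, admissible isomorphisms exist. Each of them satisfies $\psi(\Gamma_G^+)=\Gamma_H^+$. To see this, apply the inductive hypothesis to $\psi$ with a generating set of $G$ as the only tuple. The resulting automorphism is inner, so $\psi(\Gamma_G^+)=c\,\Gamma_H^+c^{-1}$ for some $c$. By Proposition 5.2, $c$ lies in $\Gamma_H^+$ up to a central element.

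By Corollary 5.3, $\psi$ matches the domains on the two sides. By Proposition 5.2, each $\psi(S_k)$ fixes a vertex of $\mathcal Q_H$.

Choose an admissible $\psi$, a vertex $x$ in the carrier of $\psi(\mathbf E)$, and vertices $x_k$ fixed by $\psi(S_k)$. Do so in a way that minimizes the natural number
$$\sum_s d(x,\psi(s)x)+\sum_k d(x,x_k), \tag{6.1}$$
where $s$ runs over a finite generating set of $G$. Fix geodesics realizing these distances, and call them the *basic paths*.

Identify $\mathbf G$ with $\mathbf H$ by $\psi$. After a conjugation, $x$ is the base vertex of $\mathcal Q_H$, and $\mathbf E$ is standard on both sides. Unless we say otherwise, $\pi_V$ and $\Omega_V$ refer to $\mathcal Q_H$.

By Corollary 5.3, each representative $\mathbf L$ fixes the corresponding vertex $x_k$. Since $\Gamma_G$ is generated by $G$ and these groups, the $\Gamma_G$-translates of the basic paths have connected union. Let $X$ be the set of $\Gamma_G$-translates of $x$ and the $x_k$.

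Call a domain *marked* if it is $\Gamma_G$-conjugate to $\mathbf E$. We shall show that no basic path has an edge with a marked label.

### 6.2. Corrections

Let $N_\Gamma$ be the normalizer of $\mathbf E$ in $\Gamma_G$. Put $\Omega=\pi_{\mathbf E}(X)$ and $p_0=\pi_{\mathbf E}(x)$. There are finitely many $N_\Gamma$-orbits of edges labelled $\mathbf E$ in the translates of the basic paths. Hence $\Omega$ has finitely many $N_\Gamma$-orbits.

We consider maps $c:\Omega\times\Omega\to\mathbf E$ and three conditions on them.

* **(C1)** $c(p,q)c(q,r)=c(p,r)$, and $c(gp,gq)=g\,c(p,q)\,g^{-1}$ for $g\in N_\Gamma$.
* **(C2)** The map $e\mapsto c(p_0,ep_0)e$, defined on the standard subgroup $E\le G$, extends to an internal automorphism of $\mathbf E$.
* **(C3)** $c(p,q)\,q=p$.

Assume (C1), and transport $c$ to the other marked domains by $\Gamma_G$. Consider paths all of whose vertices $y$ satisfy $\pi_V(y)\in\pi_V(X)$ for every marked $V$. Geodesics between points of $X$ are of this kind.

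To an edge $(y,y')$ with marked label $V$, assign the element $c(\pi_Vy,\pi_Vy')\in V$. Assign $1$ to the other edges. The product along a path is unchanged by swaps and merges. By Lemma 4.1(3) it depends only on the endpoints, and we denote it by $c(y,y')$.

**Lemma 6.2.** *Under (C1) and (C2), there is an internal automorphism $\alpha$ of $\mathbf G$ with $\alpha(g)=c(x,gx)\,g$ for all $g\in\Gamma_G$. It preserves $\mathbf G_0$ and $\mathbf E$, and it acts on $S_k$ as conjugation by $c(x,x_k)$.*

*Proof.* The formula defines a homomorphism on $\Gamma_G$. It acts on the stabilizer of $x_k$ as conjugation by $c(x,x_k)$.

Let $\alpha$ be the internal extension of its restriction to $G$. Then $\alpha$ agrees with the formula on each $\mathbf L$, and hence on $\Gamma_G$. It is trivial modulo $\mathbf G_0$, and $\alpha(\mathbf E)=\mathbf E$ by (C2).

Let $V=g\mathbf Eg^{-1}$ be marked, with $g\in\Gamma_G$. Let $y$ be a vertex of its carrier on a basic path. By Lemma 4.1(2), each label on a geodesic from $gx$ to $y$ equals $V$ or commutes with it. So $c(gx,y)$ normalizes $V$, and
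$$\alpha(V)=c(x,y)\,V\,c(x,y)^{-1}.$$
By induction along the basic path, $c(x,y)$ lies in the image of $\alpha$ for each of its vertices $y$. Hence so does each generator $s=c(x,sx)^{-1}\alpha(s)$.

Thus $\alpha$ is onto. Finitely generated residually finite groups are Hopfian, also in $\mathcal M$, so $\alpha$ is an automorphism. ∎

Suppose that (C3) also holds on the marked edges of the basic paths. Then $c(y,y')y'=y$ for each such edge. So $x$ is joined to $\alpha(s)x$, and to $c(x,x_k)x_k$, by paths made of translates of the unmarked edges alone. The isomorphism $\psi\alpha$ is admissible. If any marked edge occurs, we have therefore decreased (6.1).

**Lemma 6.3.** *No basic path has an edge with a marked label.*

*Proof in the abelian case.* Let $B,B'$ be the lattices of §4.2 on the two sides. The identification gives an internal $\Phi$-equivariant isomorphism $\iota:\mathbf B\to\mathbf B'$.

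The differences $p-q$ with $p,q\in\Omega$ generate a finitely generated $\Phi$-submodule $U$ of $\mathbf B'/B'$. It contains the image $\bar E$ of $E$. We have $\bar E\cong B/B_1$, where $B_1=\{b\in B:\iota(b)\in B'\}$ is a direct summand of $B$.

Choose an equivariant projection $\varepsilon:U\otimes\mathbb Q\to\bar E\otimes\mathbb Q$, and a finite $m\ge1$ with $m\varepsilon(U)\subset\bar E$.

Grunewald and Segal [GS] decide whether two rational vectors lie in the same orbit of an explicitly given arithmetic group acting rationally. So the following question about standard data is absolute: is there a $\Phi$-equivariant isomorphism $\iota':B\to B'$ that agrees with $\iota$ on $B_1$ and modulo $m|\Phi|$? In $\mathcal M$ the answer is yes, as $\iota$ itself shows. Hence a standard $\iota'$ exists.

Lift $(\iota-\iota')/(m|\Phi|)$ to a homomorphism $\bar E\to\mathbf E$, and sum over $\Phi$. This gives an equivariant $\lambda:\bar E\to\mathbf E$ that lifts $(\iota-\iota')/m$. Write $\bar e$ for the image of $e\in E$ in $\bar E$. Then $m\lambda(\bar e)$ maps to $\bar e$ in $\mathbf B'/B'$.

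The map $e\mapsto e-m\lambda(\bar e)$ is the identity on $E^-$ and induces $\iota'$ on the quotient. So it extends to an internal automorphism of $\mathbf E$.

Since $\mathbf B'/B'$ is divisible, the same averaging gives an equivariant section $\sigma_0:(1-\varepsilon)U\to\mathbf E$. Put
$$\sigma(u)=\lambda(m\varepsilon u)+\sigma_0(u-\varepsilon u),\qquad c(p,q)=\sigma(p-q).$$
Then $\sigma$ is an equivariant section over $U$, and $c$ satisfies (C1), (C2) and (C3). The lemma follows from minimality.

*Proof in the non-abelian case.* Choose $D$ on the side of $G$. Then $\Omega_{\mathbf E}=\mathbf F/T'$ and $N_\Gamma$ maps onto $T$, where $T,T'$ are the tame subgroups on the two sides. Let $p_i=g_iT'$, for $i\geq 0$, represent the orbits in $\Omega$, with $g_0=1$. Their stabilizers are $C_i=T\cap g_iT'g_i^{-1}$.

A *datum* consists of an internal automorphism $\beta$ of $\mathbf F$, trivial modulo $\mathbf F_0$, and elements $n_i\in\mathbf F_0$. It is *exact* if $\beta$ is conjugation by $n_i$ on each $C_i$. For an exact datum and $a,b\in T$, set
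$$c(ap_i,bp_j)=\text{the lift to }\mathbf D\text{ of }\ a\,n_i^{-1}\beta(a^{-1}b)\,n_j\,b^{-1}. \tag{6.2}$$
This is well defined and satisfies (C1). It satisfies (C2), because an automorphism of $\mathbf F$ that is trivial modulo $\mathbf F_0$ lifts to an automorphism of $\mathbf E$ that is trivial modulo $\mathbf D$.

The groups $C_i$ need not be internal, so Proposition 5.1 does not directly give an exact datum. We get around this by overspill.

For each marked edge of a basic path, fix an element of $\Gamma_G$ that carries its label to $\mathbf E$, and fix the elements $a,b$ in (6.2). The elements $c(x,sx)s$ and $c(x,x_k)$ then become fixed expressions in the datum, and these make sense for every datum. Call a datum *good* if the expressions define an internal automorphism with the properties in the last sentence of Lemma 6.2. Goodness is an internal condition, and exact data are good.

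Let $C_i^{(\nu)}$ be the internal set of $s\in\mathbf F$ such that $s$ has length at most $\nu$ in the first relative metric and $g_i^{-1}sg_i$ has length at most $\nu$ in the second. For infinite $\nu$ it contains $C_i$. By overspill there is a finite $\nu$ such that a datum is good whenever $\beta$ is conjugation by $n_i$ on each $C_i^{(\nu)}$.

Proposition 5.1(2) provides such a datum with $\beta(T)=T'$ and $n_ig_i\in T'$. For this datum the element (6.2) takes $bp_j$ to $ap_i$, which is (C3). The lemma again follows from minimality. ∎

### 6.3. End of the proof of Theorem 6.1

By Lemma 6.3, no marked domain separates $X$. In particular $N_\Gamma$ fixes $p_0$. It follows that
$$\mathbf E\cap\Gamma_G=\mathbf E\cap\Gamma_H. \tag{6.3}$$
In the non-abelian case this is (5.1). In the abelian case $\iota$ is standard, so it is an isomorphism $B\to B'$.

To each vertex $u=\gamma\Gamma_G$ of $\mathcal Q_G$ associate the set $X_u=\gamma X$ in $\mathcal Q_H$. These sets have two properties.

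* If $u$ is in the carrier of $V$, then $X_u$ meets the carrier of $V$ in $\mathcal Q_H$ and is not separated by $V$.
* If $u,u'$ are joined by an edge labelled $V$, then so are some point of $X_u$ and some point of $X_{u'}$. This follows from (6.3).

We claim that no domain $V$ separates any $X_u$. We use induction on the distance $l$ from $u$ to the carrier of $V$ in $\mathcal Q_G$, the case $l=0$ being the first property.

Let $u=u_0,\dots,u_l$ be a shortest path to that carrier. Its labels $V_1,\dots,V_l$ are distinct and different from $V$. The domain $V_1$ does not commute with $V$. Otherwise $V_1$ would preserve the carrier of $V$, and $u_0$ would be as close to it as $u_1$ is.

By induction, $\pi_{V_1}$ is constant on each $X_{u_i}$. By the second property it has the same value on $X_{u_1},\dots,X_{u_l}$, and a different value on $X_{u_0}$. The set $X_{u_l}$ meets the carrier of $V$, so the common value is $\rho_{V_1}(V)$. Lemma 4.1(4) now shows that $\pi_V=\rho_V(V_1)$ on $X_u$. This proves the claim.

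So $X=\{x\}$, and $\Gamma_G\le\Gamma_H$. The induced map $\mathcal Q_G\to\mathcal Q_H$ takes edges to edges with the same label. By Lemma 4.1(1) and (3) it is injective. Hence $\Gamma_G=\Gamma_H$. ∎

## 7. Proof of the main results

*Proof of Theorem C.* Conjugacy of two tuples in $H$ can be certified by exhibiting a conjugator. If they are conjugate in some model of $\mathsf T$, then they are conjugate in $H$, by Proposition 5.2 for the trivial ideal.

So if they are not conjugate, the completeness theorem gives a proof of this from $\mathsf T$. Conversely, such a proof shows that they are not conjugate. The algorithm searches for conjugators and for proofs in parallel. ∎

*Proof of Theorems A and B.* An isomorphism of the required kind can be found by enumeration. As above, it suffices to show that one exists as soon as one exists in some model of $\mathsf T$. So let $\varphi:\mathbf G\to\mathbf H$ be internal and take each $S_k$ to a conjugate of $S_k'$.

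Choose a finite $m$ such that both groups have special subgroups of index at most $m$. Let $G_0$ and $H_0$ be the intersections of all subgroups of index at most $m$. They are special and normal, and $\varphi(\mathbf G_0)=\mathbf H_0$.

Theorem 6.1 for the trivial ideal gives an $\alpha$ with $\varphi\alpha(G)=H$. The tuples $\varphi\alpha(S_k)$ and $S'_k$ are conjugate in $\mathbf H$. By Proposition 5.2 they are conjugate in $H$. ∎

*Proof of Corollary D.* Let $G$ and $H$ be the preimages in $\mathrm{Aut}(G_0)$ of the two finite subgroups. By Theorem C we can decide whether an automorphism is inner, and so compute presentations of $G$ and $H$.

The finite subgroups are conjugate if and only if some isomorphism $G\to H$ preserves $G_0$. By Theorem 6.1, this holds as soon as it holds in some model of $\mathsf T$. ∎

*Proof of Corollary E.* By the Borel conjecture for CAT(0) groups, proved in these dimensions by Bartels and Lück [BL], two such manifolds are homeomorphic if and only if their fundamental groups are isomorphic. ∎

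## 8. Proof of Proposition 5.1

### 8.1. Removing the conditions of finite index

Let $J$ be the group algebra of $F/F_0$ over the field with two elements. Replace $F$ by $J\rtimes F$, and similarly for $F'$. These groups still form irreducible pairs with $F_0$ and $F_0'$.

Add $J$ to $S$ and to each $S_i$; we may assume $r\geq1$. An element centralizing $J$ projects into $\mathbf F_0$. An automorphism fixing $J$ pointwise induces an automorphism of $\mathbf F$ that is trivial modulo $\mathbf F_0$. Every conjugation agrees on $J$ with conjugation by an element of $F'$, so we can normalize $\beta$ to fix $J$.

It therefore suffices to prove the proposition without the conditions involving $\mathbf F_0$.

### 8.2. Centralizers

We use Lemma 3.3 throughout. It implies that the centralizer in $T$ of a loxodromic element of $\mathbf F_0$ is virtually cyclic. Finite subgroups of $\mathbf F$ have bounded order.

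**Lemma 8.1.** *Let $\sigma$ be a geodesic of infinite length. Let $\Lambda$ be an infinite subgroup, each element of which moves the endpoints of $\sigma$ by an infinitesimal fraction of its length. Then $\Lambda$ centralizes a loxodromic element $h\in\Lambda\cap\mathbf F_0$. The axis of $h$ follows $\sigma$, except along an infinitesimal fraction of it.*

*Proof.* By hyperbolicity, commutators of elements of $\Lambda$ move the middle third of $\sigma$ by a uniformly finite amount. By acylindricity there are finitely many of them.

So for $a,b\in\Lambda\cap\mathbf F_0$ we have $[a^k,b]=[a^l,b]$ for some $k\ne l$. Then $a$ and $b$ commute, by (S1).

Let $h\ne1$ lie in $\Lambda\cap\mathbf F_0$. If it lay in a proper firm subgroup, all its finite powers would move the middle third by a uniformly finite amount. This contradicts acylindricity. So $h$ is loxodromic, and its axis follows $\sigma$.

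The group $\Lambda$ normalizes the cyclic centralizer of $h$ in $\mathbf F_0$. It cannot invert $h$, since it does not reverse $\sigma$. ∎

A *marking* is a finite list of internal subsets of $T$, which includes standard representatives $\mathbf L$ of the proper firm subgroups. The group $T$ is generated by a finite set together with the marked sets.

An automorphism of $T$ that is inner on each marked set extends to an internal automorphism of $\mathbf F$. Indeed, the internal extension of its restriction to $F$ agrees with it on each $\mathbf L$, and the same holds for its inverse.

A *tame splitting* is a splitting of $T$ as a finite graph of groups with finite edge groups, in which each marked set is elliptic. Each vertex group $W$ is generated by an internal set $\Sigma_W\subset T$, made of a finite set and finitely many conjugates of marked sets [Gu, §1.4].

Let $\mathbf W$ be the internal subgroup generated by $\Sigma_W$. Replacing each $W$ by $\mathbf W$ gives an internal splitting of $\mathbf F$. The inverse of the natural map is obtained by writing the generators of $F$ in the splitting of $T$. In particular $\mathbf W\cap T=W$.

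**Lemma 8.2.** *Let $W$ be a vertex group of a tame splitting, possibly $T$ itself, and let $C\le W$ be finite.*

1. *The $T$-conjugates of $C$ inside $W$ form finitely many $W$-conjugacy classes.*
2. *If $g\in\mathbf W$ and $g^{-1}Cg\le W$, then some element of $W$ induces the same map on $C$ as $g$ does.*

*Proof.* (1) A conjugate by an element outside $W$ fixes an edge at the vertex of $W$. So it is $W$-conjugate into one of finitely many finite edge groups.

(2) Let $v$ be the vertex fixed by $\mathbf W$ in the internal Bass–Serre tree. For $f\notin\mathbf W$, write the first edge of $[v,fv]$ as $r(f)e$, where $r(f)\in\mathbf W$ and $e$ is one of finitely many fixed edges. For $f\in\mathbf W$ put $r(f)=f$. The map $r$ is $\mathbf W$-equivariant up to finite error, and it takes points at finite distance to points at finite distance.

The group $C$ moves $1$ and $g$ by finite amounts, so it does the same to every point of a geodesic between them. Applying $r$ gives an internal sequence $1=g_0,\dots,g_\nu=g$ in $\mathbf W$ with $g_k^{-1}g_{k+1}\in W$ and $g_k^{-1}Cg_k\le W$.

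Consider the homomorphisms $c\mapsto g_k^{-1}cg_k$. By Lemma 4.2, each is $T$-conjugate to a standard one. By overspill, finitely many standard ones suffice. By (1), they form finitely many $W$-conjugacy classes.

By overspill again, the conjugators to fixed representatives have uniformly finite length. So the class is an internal function of $k$. Consecutive values agree, so it is constant. ∎

*Proof of Proposition 5.1(1).* We may assume that $g\notin T$. If $\langle S\rangle$ is finite, use Lemma 8.2 with $W=T$.

Otherwise, apply Lemma 8.1 to $\langle S\rangle$ and a geodesic from $1$ to $g$. The element $h$ has finite translation length, and both endpoints are at finite distance from its axis. So $g\in h^\nu T$ for some internal integer $\nu$. ∎

### 8.3. One-ended vertex groups

We turn to part (2). Mark the sets $S_i$ and the $\mathbf L$. Every marked set is conjugate into $T$ and into $T'$. By part (1), its conjugates inside $T$ are all $T$-conjugate, and similarly for $T'$. So we have a marking on each side.

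Call an internal automorphism *permitted* if it is inner on each marked set. It suffices to find a permitted $\beta$ with $\beta(T)=T'$. Indeed, if $\beta$ is conjugation by $m_i$ on $S_i$, part (1) for $T'$ gives $m_ig_i=z_it_i$, where $z_i$ centralizes $\beta(S_i)$ and $t_i\in T'$. We then take $n_i=z_i^{-1}m_i$.

We may therefore change the identification of $\mathbf F$ with $\mathbf F'$ by permitted automorphisms. Write $d'$ for the second relative metric. An element is loxodromic for one metric if and only if it is for the other, since the proper firm subgroups agree.

**Lemma 8.3.** *Let $W$ be a vertex group of a tame splitting of $T$. Suppose that $W$ does not split over a finite group relative to the conjugates of marked sets that it contains. Then some permitted automorphism takes $\Sigma_W$ into $T'$.*

*Proof.* This is the shortening argument of Rips and Sela [RS]. Choose a permitted $\beta$ and a point $o$ that minimize
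$$\lambda=\max_{s\in\Sigma_W}d'(o,\beta(s)o).$$
We may assume $\beta=1$. If $\lambda$ is finite we are done, after a conjugation. Suppose that it is infinite.

Dividing $d'$ by $\lambda$ and taking standard parts gives an action of $W$ on an $\mathbb R$-tree. The marked sets are elliptic. There is no global fixed point, by the minimality of $\lambda$. Pass to the minimal subtree.

By Lemma 8.1, an infinite arc stabilizer is virtually cyclic and fixes pointwise a line containing the arc, namely the limit of the axis of $h$. The stabilizer of any subarc fixes the same line. So tripods and unstable arcs have finite stabilizers, and ascending chains of arc stabilizers terminate.

Under these hypotheses, Guirardel's theorem for finitely generated pairs [Gu, Theorem 5.1] gives an alternative. Either $W$ splits over the stabilizer of a tripod or an unstable arc, relative to the marked sets, or the tree is a graph of simplicial, axial and Seifert-type actions.

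The first case is excluded by hypothesis. An axial vertex group is not virtually cyclic, yet it virtually centralizes a loxodromic element, so none occurs.

Thus $W$ splits as a finite graph of groups with infinite virtually cyclic edge groups. Each vertex group is elliptic, or of Seifert type with finite kernel. The marked sets lie in elliptic vertex groups. Fix generating sets for the vertex groups that include finite generating sets of the edge groups.

Let $\epsilon>0$ be real. For a vertex group of Seifert type, there is an automorphism that is inner on its point stabilizers and makes the generators move some point of the tree by less than $\epsilon$; see [RS, §5] and, in the presence of torsion, [RW, §4]. Extend these automorphisms to $T$. After applying them, each vertex group has a base point that its generators move by at most $\epsilon\lambda$.

Consider an edge group, and a generator $h$ of an infinite cyclic normal subgroup of it contained in $\mathbf F'_0$. Below, $c$ denotes a finite constant that is independent of $\epsilon$. There are three cases.

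* If $h$ is not loxodromic, acylindricity puts both adjacent base points within $c\epsilon\lambda$ of an orbit of diameter one.
* If $h$ is loxodromic and the edge group inverts it, both base points are within $c\epsilon\lambda$ of the centre of an inversion of its axis.
* If $h$ is loxodromic and central, both base points are within $c\epsilon\lambda$ of its axis, and its translation length is at most $c\epsilon\lambda$. An internal power of the Dehn twist by $h$ brings them within $c\epsilon\lambda$ of each other.

Do this for every edge. We obtain a permitted automorphism for which $\Sigma_W$ moves some point by at most $c\epsilon\lambda$. For small $\epsilon$ this contradicts the minimality of $\lambda$. ∎

### 8.4. Splittings over finite groups

Reduced tame splittings have a bounded number of edges, by Grushko's theorem applied to the torsion-free subgroup $T\cap\mathbf F_0$ relative to the marked sets. So there is a reduced tame splitting $\mathcal G$ of $T$ whose vertex groups satisfy the hypothesis of Lemma 8.3.

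Apply the lemma to the vertex groups one at a time, adding each $\Sigma_W$ to the marking once it has been treated. Then do the same on the other side, with the enlarged marking, to obtain a reduced splitting $\mathcal G'$ of $T'$.

Each vertex group of $\mathcal G$ is now conjugate into $T'$, and is elliptic in $\mathcal G'$ because it is marked. Each vertex group of $\mathcal G'$ is conjugate into $T$. It is elliptic in $\mathcal G$, because it has no relative splitting over a finite group.

So the two internal splittings of $\mathbf F$ have the same elliptic subgroups. Two reduced splittings over finite groups with the same elliptic subgroups are joined by slide moves ([Fo], [GL, Theorem 7.2]). This theorem is also the tool used in [DGu] for groups with infinitely many ends. We apply it inside $\mathcal M$.

The vertex groups of $\mathcal G$ and $\mathcal G'$ themselves correspond by conjugations in $\mathbf F$. This is clear for finite vertex groups. An infinite vertex group $W$ is conjugate into the corresponding $W'$, which is conjugate back into $W$. By Proposition 5.1(1), the composite is conjugation by an element of $T$. That element fixes the vertex of $W$, so both inclusions are equalities. We may thus regard $\mathcal G$ and $\mathcal G'$ as graphs of groups with the same vertex groups.

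Consider such graphs of groups up to isomorphisms that are inner on the vertex groups. By Lemma 8.2(1), those obtained from $\mathcal G$ by finitely many slides fall into finitely many classes $\mathcal G_1,\dots,\mathcal G_m$.

An internal slide is specified by an element of some $\mathbf W$ that conjugates one edge group into another. Its outcome depends only on the induced map between these finite groups. By Lemma 8.2(2), the same map is induced by an element of $W$.

So the internal set of graphs of groups that are internally isomorphic to one of $\mathcal G_1,\dots,\mathcal G_m$ is closed under slides. It therefore contains $\mathcal G'$.

An internal isomorphism from $\mathcal G_j$ to $\mathcal G'$ is again specified by elements that conjugate finite edge groups to one another. By Lemma 8.2(2), $\mathcal G_j$ and $\mathcal G'$ are isomorphic.

We obtain an isomorphism $T\to T'$ that agrees on each vertex group with a conjugation in $\mathbf F$. As in §8.2, it extends to a permitted automorphism $\beta$, and $\beta(T)=T'$. This completes the proof of Proposition 5.1. ∎
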